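\documentclass[10pt, oneside]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bA}{\mathbf A}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dlog}{dlog}

\title{On logarithmic nonabelian Hodge theory without nilpotence\\ in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a projective, log smooth and saturated log scheme of any dimension, varying in a family of finite type over $\mathbb Z$, and fix a rank $r$. For all large $p$ and all levels $m$, we prove that the stack of rank $r$ log $\cD^{(m)}$-modules on $X$ and the stack of rank $r$ parabolic Higgs bundles are isomorphic \'etale locally on the Hitchin base. No condition is put on the residues or on the $p^{m+1}$-curvature. The isomorphism preserves stability and can be chosen compatible with tensor products. In level $0$ it identifies the whole log de Rham complex with the Higgs complex.
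\end{abstract}

\section{Introduction}

Simpson's correspondence \cite{Si} relates flat bundles and Higgs bundles on a complex projective manifold. It allows Higgs fields with arbitrary eigenvalues, and it respects stability, tensor products and cohomology. Its counterpart in characteristic $p$, due to Ogus and Vologodsky \cite{OV}, is confined to a divided power neighborhood of the zero Higgs field. The same is true of the log version of Schepler \cite{S}, the higher level version of Gros, Le Stum and Quir\'os \cite{GLQ}, and their common generalization by Ohkawa \cite{Oh}. In this article we remove this restriction in large characteristic.

We first explain where the restriction comes from. Let $X'$ be the $(m+1)$-st Frobenius twist of $X$. The sheaf of log differential operators of level $m$ gives an indexed Azumaya algebra on the log cotangent bundle of $X'$ \cite{Oh}. A lifting of $X'$ modulo $p^2$ splits it near the zero section, and the Cartier transform is the resulting Morita equivalence. A module whose curvature is not nilpotent is supported on another subscheme, its spectral scheme, and a splitting is needed there.

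On a curve such splittings exist because the Brauer group of the spectral curve vanishes. Starting from the work of Bezrukavnikov and Braverman \cite{BB}, Groechenig \cite{G} and Chen--Zhu \cite{CZ} proved that the de Rham and Higgs stacks of a curve are isomorphic \'etale locally on the Hitchin base. Logarithmic versions for curves were studied by de Cataldo--Zhang \cite{dCZ}, Barz \cite{Ba} and Shen \cite{Sh}, among others. In higher dimension the spectral schemes are singular and non-reduced, they do not form a flat family (see \cite{CN}), and their Brauer groups need not vanish. Moreover, non-closed global one-forms obstruct the splitting already in rank one (see \cite{Z}), so some hypothesis is necessary.

Our main result is the following. Fix a family of finite type of projective, log smooth and saturated log schemes, and a rank $r$. Examples are smooth varieties with a simple normal crossing divisor, and semistable degenerations. Then for every member $X$ of large characteristic and every $m$, \emph{the stack of log $\cD^{(m)}$-modules of rank $r$ on $X$ and the stack of parabolic Higgs bundles of rank $r$ on $X'$ become isomorphic over an \'etale cover of the whole Hitchin base} (Theorem \ref{main}). The isomorphism preserves stability. It can be chosen compatible with tensor products (Theorem \ref{tensor}) and, for $m=0$, with cohomology in all degrees (Theorem \ref{coh}).

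The key step is a splitting criterion valid for every $p$ (Theorem \ref{split}). We multiply the Higgs field by a formal parameter $t$. The obstruction to a splitting is then the reduction of an explicit $p$-torsion class with values in the Witt vectors of a \emph{lifting} of the spectral scheme to characteristic zero. It therefore vanishes as soon as one coherent cohomology group of the lifting has no $p$-torsion. Artin approximation and additivity in $t$ lead from formal $t$ to $t=1$.

Several ideas are borrowed. Twisting by an invertible module over the spectral algebra, and using the group of all such modules, follows \cite{CZ} and Heuer's $p$-adic Simpson correspondence \cite{H}. Our gluing functions are an Artin--Hasse version of the exponential twisting of Lan, Sheng and Zuo \cite{LSZ}. That the obstruction should lift to mixed characteristic is suggested by the Hodge--Tate gerbe of Bhatt and Lurie \cite{BL}, although we use no prismatic theory.

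The result has limits. The bound on $p$ depends on $r$ and is not explicit, so for nilpotent objects the earlier theorems have weaker hypotheses. As on curves, the isomorphism depends on a choice. We do not treat direct images.

The paper is arranged as follows. The second section introduces splitting modules. In the third section we attach a Witt vector cocycle to a Higgs field, and in the fourth we deduce the splitting criterion. The fifth section constructs the correspondence. The last section proves the two compatibilities.

\subsection{Conventions}

We denote by $k$ an algebraically closed field of characteristic $p$ and put $W=W(k)$. We fix a sharp fs monoid $Q$, possibly zero. Every base scheme carries the log structure defined by $Q\setminus\{0\}\to 0$.

A \emph{log variety} over a ring $R$ is an fs log scheme, log smooth and saturated over $\Spec R$, whose underlying scheme is projective over $R$. It is flat over $R$. We write $\Omega^1$ for the sheaf of log differentials, $n$ for its rank and $\cT$ for its dual. Over $k$, a log variety is of Cartier type \cite{T}.

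For a log variety $X$ over $k$ and $m\geq0$, we put $q=p^{m+1}$ and denote by $F:X\to X'=X^{(m+1)}$ the $(m+1)$-st relative Frobenius morphism. Algebras are commutative, except for $\cD^{(m)}$.

\section{Splitting modules}

In this section we reduce the correspondence to the existence of one object of rank one. For the sheaf $\cD^{(m)}$ of log differential operators of level $m$ we refer to \cite{M} and \cite[\S3]{Oh}.

The $p^{m+1}$-curvature map sends $\cT_{X'}$ into the center of $\cD^{(m)}$. In log coordinates it sends the $a$-th basis vector to $\partial_{\langle q\varepsilon_a\rangle}$ \cite[\S\S3.2, 4.2]{Oh}. The resulting action of $\cT_{X'}$ on a $\cD^{(m)}$-module is called its \emph{curvature}. We use three facts.
\begin{enumerate}
\item[(C1)] The curvature of a tensor product is the sum of the curvatures. Indeed, the intermediate coefficients in the Leibniz rule for $\partial_{\langle q\varepsilon_a\rangle}$ have the form $p!/(i!\,j!)$ with $i,j<p$.
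\item[(C2)] For a $k$-scheme $S$, the horizontal functions on $X\times S$ are the functions on $X'\times S$. This follows by iterating the Cartier isomorphism \cite[Theorem 4.12]{K} in degree $0$.
\item[(C3)] Pull-back along $X\to X^{(m)}$ takes $\cD^{(0)}$-modules to $\cD^{(m)}$-modules, and takes the $p$-curvature to the $p^{m+1}$-curvature (\cite[Proposition 3.4.1]{M}, \cite[\S4.1.2]{Oh}).
\end{enumerate}

Let $B$ be a quasi-coherent $\cO_{X'}$-algebra and $\tau\in\Gamma(X',B\otimes\Omega^1_{X'})$. We denote by $\fa(\tau)\subset B$ the ideal generated by the coefficients of $\tau$. A \emph{$B$-linear $\cD^{(m)}$-module} is an $F^*B$-module with a $\cD^{(m)}$-action which extends that of $\cO_X$ and commutes with $B$.

\begin{defi}
A splitting module of level $m$ for $\tau$ is a $B$-linear $\cD^{(m)}$-module which is invertible over $F^*B$ and has curvature $\tau$.
\end{defi}

By (C3), a splitting module of level $0$ on $X^{(m)}$ gives one of level $m$ on $X$.

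\begin{pro}\label{morita}
Let $\cL$ be a splitting module for $\tau$. Then $M_0\mapsto\cL\otimes_{F^*B}M_0$ is an equivalence from the category of $B$-linear $\cD^{(m)}$-modules of curvature zero to the category of those of curvature $\tau$.
\end{pro}

\begin{proof}
The dual of the stratification of $\cL$ makes $\cL^{-1}$ a $B$-linear $\cD^{(m)}$-module. By (C1) it has curvature $-\tau$, and tensoring with it is a quasi-inverse.
\end{proof}

\section{The Witt vector cocycle}

In this section and the next one we take $m=0$. The projection $X'\to X$ is an isomorphism on underlying schemes and on log de Rham complexes. We identify them and write simply $\cO$ and $\Omega^1$. Then $F$ is the absolute Frobenius, and $f^p\otimes1=1\otimes f$ in $F^*B$.

The $p$-curvature of a rank one connection is additive in the connection form. For $b\in B$ and a closed form $\beta$, Jacobson's formula shows that
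\begin{equation}\label{curv}
d+b\beta\quad\text{has curvature}\quad b^p\otimes\beta-b\otimes{\sf C}\beta,
\end{equation}
where $\sf C$ is the Cartier operator.

We fix a log variety $\cX$ over $W$ lifting $X'$, and denote by $\tilde\cO$ the structure sheaf of its $p$-adic completion. Choose a finite cover of $\cX$ by affine opens $U_i$ on which $\Omega^1$ is free. On the completion of each $U_i$ choose a lifting $\phi_i$ of the absolute log Frobenius, compatible with the Frobenius of $W$ and with multiplication by $p$ on $Q$. Let $\zeta_i:\Omega^1\to\Omega^1$ be the reduction of $\phi_i^*/p$. As in \cite{DI}, it is $p$-linear, its values are closed, and ${\sf C}\zeta_i={\rm id}$.

\subsection{Comparison of two Frobenius liftings}

For Witt vectors, we denote by $[x]$, $V$ and ${\rm gh}_\nu$ the Teichm\"uller lift, the Verschiebung and the $\nu$-th ghost component. For any ring $\Lambda$, the Witt vector Frobenius induces a ring homomorphism
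\begin{equation}\label{teich}
\Lambda=W(\Lambda)/VW(\Lambda)\longrightarrow W(\Lambda)/p,\qquad x\longmapsto[x]^p .
\end{equation}
For a $\mathbb Z_{(p)}$-algebra $\Lambda$, let $E:W(\Lambda)\to1+t\Lambda[[t]]$ be the Artin--Hasse homomorphism. It is given by the integral power series $E(w)=\exp\bigl(\sum_\nu{\rm gh}_\nu(w)t^{p^\nu}/p^\nu\bigr)$. For any derivation $d$ we have
\begin{equation}\label{AH}
\dlog E(w)=\sum_{\nu\ge0}t^{p^\nu}D_\nu(w),\qquad D_\nu(w)=\sum_{i\le\nu}w_i^{p^{\nu-i}-1}dw_i .
\end{equation}
The map $D_\nu$ is additive and $d\,{\rm gh}_\nu=p^\nu D_\nu$. If $dx=0$, then $D_\nu([x]w)=x^{p^\nu}D_\nu(w)$. In particular $D_\nu$ induces a map $W(\tilde\cO)/p\to\Omega^1$.

\begin{lemm}\label{u}
On $U_{ij}$ there are maps $u_{ij}:\Omega^1\to W(\tilde\cO)/p$, linear for the module structure \eqref{teich}, such that $u_{ij}+u_{jl}=u_{il}$ and
\[
D_\nu\circ u_{ij}=\zeta_j^{\nu+1}-\zeta_i^{\nu+1}\qquad(\nu\geq0).
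\]
\end{lemm}

\begin{proof}
Dwork's lemma says that a sequence $(x_\nu)$ in $\tilde\cO$ is the ghost vector of a Witt vector if $x_{\nu+1}\equiv\phi_i(x_\nu)$ modulo $p^{\nu+1}$ for all $\nu$. It gives a ring homomorphism $s_i:\tilde\cO\to W(\tilde\cO)$ with ${\rm gh}_\nu s_i=\phi_i^\nu$.

For a section $y$ of the log structure, $\phi_i(y)/y^p$ lies in $1+p\tilde\cO$. So the same lemma gives a unit $v_i(y)\in1+VW(\tilde\cO)$ with ghost components $\phi_i^\nu(y)/y^{p^\nu}$. Define $u(f)$ and $u^{\log}(y)$ by
\[
s_j(f)-s_i(f)=Vu(f),\qquad v_j(y)/v_i(y)=1+Vu^{\log}(y).
\]
Since $Vx\cdot Vx'=pV(xx')$, the ideal $VW(\tilde\cO)/pVW(\tilde\cO)$ has square zero. Through $V$ it is identified with the module $W(\tilde\cO)/p$ of \eqref{teich}. If $\alpha$ is the structure map of the log structure, then $s_i(\alpha y)=[\alpha y]v_i(y)$, as one sees on ghost components. Hence $(u,u^{\log})$ is a log derivation with values in $W(\tilde\cO)/p$. It vanishes on $W$, on $Q$ and on $p\tilde\cO$, so it defines $u_{ij}$. The cocycle relation is clear.

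Both sides of the last formula are $p^{\nu+1}$-linear, so we may evaluate them on $\dlog y$. We have
\[
\phi_j^{\nu+1}(y)/\phi_i^{\nu+1}(y)=1+p\,{\rm gh}_\nu\bigl(u^{\log}(y)\bigr).
\]
Applying $\dlog$, dividing by $p^{\nu+1}$ and reducing modulo $p$ gives the formula.
\end{proof}

Let $h_{ij}:\Omega^1\to\cO$ be the zeroth component of $u_{ij}$, so that $dh_{ij}=\zeta_j-\zeta_i$.

\begin{defi}
Let $B$ be an $\cO$-algebra and let $\sigma\in\Gamma(B\otimes\Omega^1)$ satisfy $\fa(\sigma)^p=0$. We denote by $\cK(\sigma)$ the invertible $F^*B$-module with generators $e_i$ on $U_i$ and with
\[
e_j=\exp(-h_{ij}(\sigma))\,e_i,\qquad\nabla e_i=-\zeta_i(\sigma)\,e_i .
\]
\end{defi}

This is a splitting module for $\sigma$ by \eqref{curv}, and $\cK(\lambda\sigma)\otimes\cK(\lambda'\sigma)=\cK((\lambda+\lambda')\sigma)$ for scalars $\lambda,\lambda'$. Tensoring with it is the exponential twisting of \cite{LSZ}, which is the inverse Cartier transform up to a sign convention.

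\subsection{The cocycle}

Let $B$ be a $p$-torsion free $\tilde\cO$-algebra and $\tau\in\Gamma(B\otimes\Omega^1_{\cX})$. A bar denotes reduction modulo $p$, taken coordinatewise for Witt vectors.

For $i<j$ we choose a basis $(\omega_a)$ of $\Omega^1_\cX$ on $U_{ij}$ and liftings $u_{ij,a}\in W(\tilde\cO(U_{ij}))$ of $u_{ij}(\omega_a)$. The liftings exist because $W(\tilde\cO)$ is $p$-torsion free and acyclic on affine opens. Write $\tau=\sum_a\tau_a\otimes\omega_a$ and put
\begin{gather*}
b_{ij}(\tau)=\sum_a[\tau_a]^p\,u_{ij,a}\in W(B),\qquad
w_{ij}(\tau)=\sum_a[1\otimes\bar\tau_a]\,(\bar u_{ij,a}\otimes1)\in W(F^*\bar B),\\
\alpha_i(\tau)=-\sum_{\nu\ge0}\sum_a t^{p^\nu}(1\otimes\bar\tau_a)^{p^\nu}\,\zeta_i^{\nu+1}(\omega_a).
\end{gather*}
The form $\alpha_i(\tau)$ does not depend on the basis, so it is defined on $U_i$. It is closed and additive in $\tau$. We write $\delta$ for the \v Cech differential.

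\begin{pro}\label{cocycle}
{\rm(1)} The connection $d+\alpha_i(\tau)$ has curvature $t\bar\tau$, and
\[
\alpha_j(\tau)-\alpha_i(\tau)=-\dlog E(w_{ij}(\tau)).
\]

{\rm(2)} There is a unique $2$-cochain $c$ of $W(B)$ with $\delta b(\tau)=pc$. It satisfies $\delta w(\tau)=1\otimes V\bar c$.

{\rm(3)} Let $\sigma=\sum_{s=1}^l\epsilon_s\tau^{(s)}$ with $\epsilon_s\in\mathbb Z$. There is a unique $1$-cochain $c'$ of $W(B)$ with $\sum\epsilon_sb(\tau^{(s)})-b(\sigma)=pc'$. It satisfies $\sum\epsilon_sw(\tau^{(s)})-w(\sigma)=1\otimes V\bar c'$.
\end{pro}

\begin{proof}
By \eqref{curv} the curvature in (1) is
\[
\sum_{\nu,a}(t\bar\tau_a)^{p^\nu}\otimes\zeta_i^{\nu}(\omega_a)-\sum_{\nu,a}(t\bar\tau_a)^{p^{\nu+1}}\otimes\zeta_i^{\nu+1}(\omega_a)=t\bar\tau .
\]
The second formula of (1) follows from \eqref{AH} and Lemma \ref{u}.

The class of $b_{ij}(\tau)$ in the $B$-module $W(B)/p$ is the contraction of $\tau$ with $u_{ij}$. It is therefore a cocycle, additive in $\tau$. Since $W(B)$ is $p$-torsion free, $c$ and $c'$ exist, are unique, and are functorial in $B$.

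It thus suffices to prove the two identities for $w$ when $B$ is the symmetric algebra of $\cT^{\oplus l}$ with its tautological sections. In this case $\bar B$ is locally a polynomial ring over $\cO$, so the relative Frobenius
\[
\rho:F^*\bar B\to\bar B,\qquad f\otimes x\mapsto fx^p,
\]
is injective. We have $\rho(w_{ij})=\bar b_{ij}$. We also have $\rho(1\otimes Vz)=pz$ for every $z\in W(\bar B)$. Both identities hold after applying $\rho$, and hence they hold.
\end{proof}

\section{The splitting theorem}

The goal of this section is to construct splitting modules. For use in the last section, we construct them together with finitely many prescribed relations.

\begin{defi}
Let $\cX$ be a log variety over a noetherian ring $R$ and let $A$ be an $R$-algebra of finite type. A spectral system over $A$ consists of a coherent algebra $B$ on $\cX\times\Spec A$, a section $\tau$ of $B\otimes\Omega^1_\cX$, and a finite, possibly empty, set of relations.

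A relation consists of a coherent algebra $C$, algebra homomorphisms $f_1,\dots,f_l:B\to C$ and integers $\epsilon_1,\dots,\epsilon_l$, such that $\fa(\sigma)$ is nilpotent for $\sigma=\sum\epsilon_sf_s(\tau)$.

The complex of the system is $K=[B\xrightarrow{\partial}\bigoplus C]$, placed in degrees $0$ and $1$. The sum runs over the relations, and $\partial=\sum\epsilon_sf_s$.
\end{defi}

For a scheme $T$ over $A$, we denote by $B_T$ the pull-back of $B$.

\begin{theo}\label{split}
Let $\cX$ be a log variety over $W$ lifting $X'$, with a spectral system over a $W$-algebra $A$. Assume that $B$ and all the $C$ are $p$-torsion free, that $\fa(\sigma)^p=0$ for every relation, and that
\[
H^2(\cX\times\Spec A,K)\ \text{ has no $p$-torsion.}
\]
Then there are an \'etale surjection $T\to\Spec A/p$, with $T$ affine, and a splitting module $\cL$ for $\tau$ over $B_T$, with the following properties.

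{\rm(1)} $\cL$ is numerically trivial on the geometric fibers of $\Spec F^*B_T\to T$.

{\rm(2)} For every relation, $\bigotimes_s(f_s^*\cL)^{\otimes\epsilon_s}\cong\cK(\sigma)$ as $C_T$-linear connections.
\end{theo}

\begin{proof}
\emph{Step 1: the obstruction vanishes.} Take the $p$-adic completions of the rings of sections of $B$ and $C$ on the opens $U_{i_0\dots i_j}\times\Spec A$. Let $\mathcal C_\nu$ be the total \v Cech complex of $[W_\nu(B)\to\bigoplus W_\nu(C)]$ formed with these rings. Its differential is $(x,y)\mapsto(\delta x,\partial x-\delta y)$, where $\partial=\sum\epsilon_sW_\nu(f_s)$.

By the theorem on formal functions, $H^2(\mathcal C_1)=H^2(K)\otimes_A\hat A$. This has no $p$-torsion because $\hat A$ is flat over $A$. Consider the exact sequence
\[
0\longrightarrow\mathcal C_1\xrightarrow{\ V^\nu\ }\mathcal C_{\nu+1}\longrightarrow\mathcal C_\nu\longrightarrow0 .
\]
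The ghost map ${\rm gh}_\nu:\mathcal C_{\nu+1}\to\mathcal C_1$ is a map of complexes and ${\rm gh}_\nu V^\nu=p^\nu$. So $V^\nu$ is injective on $H^2$. It follows that $H^1(\mathcal C_{\nu+1})\to H^1(\mathcal C_\nu)$ is surjective and, by induction, that no $H^2(\mathcal C_\nu)$ has $p$-torsion.

For each relation we have $b(\sigma)=0$, since $\fa(\sigma)^p=0$. By Proposition \ref{cocycle}, the differential of $(b(\tau),0)$ is therefore $p(c,c')$. The terms of $\mathcal C_\nu$ are $p$-torsion free, so $(c,c')$ is a cocycle. Its class is killed by $p$, so it is a coboundary in every $\mathcal C_\nu$. By the surjectivity on $H^1$, primitives can be chosen compatibly in $\nu$. We obtain a $1$-cochain $x$ of $W(B)$ and $0$-cochains $y$ of $W(C)$ with
\[
\delta x=c,\qquad\partial x-\delta y=c' .
\]

\emph{Step 2: a formal splitting module.} Put
\[
g_{ij}=E\bigl(1\otimes V\bar x_{ij}-w_{ij}(\tau)\bigr).
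\]
This is a cocycle by Proposition \ref{cocycle} (2). The factor $E(1\otimes V\bar x_{ij})$ is horizontal, so $\dlog g_{ij}=\alpha_j(\tau)-\alpha_i(\tau)$. Hence the connections $d+\alpha_i(\tau)$ glue, modulo each power of $t$, to a splitting module for $t\bar\tau$. It is trivial modulo $t$.

For each relation, Proposition \ref{cocycle} (3) gives
\[
\prod_sf_s(g)^{\epsilon_s}=E(-w(\sigma))\cdot\delta E(1\otimes V\bar y),\qquad
\sum_s\epsilon_sf_s(\alpha_i(\tau))=\alpha_i(\sigma).
\]
The $\nu$-th coordinate of $w_{ij}(\sigma)$ is homogeneous of degree $p^\nu$ in the coefficients of $\sigma$, so it vanishes for $\nu\geq1$. Thus $E(-w_{ij}(\sigma))=\exp(-th_{ij}(\sigma))$, and likewise $\alpha_i(\sigma)=-t\zeta_i(\sigma)$. The horizontal units $E(1\otimes V\bar y_i)$ therefore define an isomorphism as in (2), with $t\sigma$ in place of $\sigma$.

\emph{Step 3: passage to $t=1$.} Put $Y=\Spec A/p$. A connection is an $\cO_{X'}$-linear map between coherent sheaves. So Grothendieck's existence theorem algebraizes the splitting module and the isomorphisms of Step 2 over $(A/p)[[t]]$.

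The functor of isomorphism classes of such data is locally of finite presentation over $Y\times\mathbb A^1$. Let $z\in Y(k)$. By Artin approximation \cite[Theorem 1.12]{A}, such data exist on an affine \'etale neighborhood $T'$ of $(z,0)$, with line bundle trivial on the fiber over the marked point. Numerical triviality is an open condition in proper families \cite[Th\'eor\`emes 4.6, 4.7]{Kl}. After shrinking $T'$ we may assume that it holds on all fibers.

For $\lambda\in k$, let $T'_\lambda$ be the fiber of $T'$ over $t=\lambda$. It is \'etale over $Y$. The fiber of $T'$ over $z$ is nonempty and \'etale over $\mathbb A^1$. Hence $z$ lies in the image of $T'_\lambda$ for all but finitely many $\lambda$. Choose $\lambda$ such that this holds for both $\lambda$ and $1-\lambda$.

On $T'_\lambda\times_YT'_{1-\lambda}$ we have splitting modules for $\lambda\tau$ and for $(1-\lambda)\tau$. Their tensor product is a splitting module for $\tau$ satisfying (1) and (2). Finitely many of these schemes cover $Y$.
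\end{proof}

We now check the hypothesis in large characteristic. Let $R$ be a finitely generated domain of characteristic zero. By \emph{shrinking} $R$ we mean inverting a nonzero element.

\begin{cor}\label{large}
Let $\cX$ be a log variety over $R$ with a spectral system over $A$. After shrinking $R$, the conclusion of Theorem \ref{split} holds for $X'=\cX\otimes_Rk$ and the induced system, for every $k$ and every homomorphism $R\to k$.
\end{cor}

\begin{proof}
The $A$-modules $H^j(K)$ are finitely generated. By generic freeness we may assume that they, as well as $B$ and the $C$, are flat over $R$. We may also assume that $R$ is smooth over $\mathbb Z$, and that $\fa(\sigma)^p=0$ for all primes $p$ not invertible in $R$. Then $R\to k$ lifts to $R\to W$. The module $H^2(K\otimes_RW)=H^2(K)\otimes_RW$ is flat over $W$, so Theorem \ref{split} applies.
\end{proof}

\begin{rem}
Flatness of $B$ over $A$ is not needed. This is what allows us to work over the whole Hitchin base.
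\end{rem}

\section{The Cartier transform without nilpotence}

We now return to an arbitrary level $m$.

\subsection{The two stacks}

Let $X$ be a log variety over $k$.

\begin{defi}
For a $k$-scheme $S$, we denote by ${\rm MIC}^{(m)}_r(S)$ the groupoid of $\cD^{(m)}_{X\times S/S}$-modules which are locally free of rank $r$ over $\cO_{X\times S}$.

We denote by ${\rm HIG}^{(m)}_r(S)$ the groupoid of pairs $(M_0,\theta)$, where $M_0\in{\rm MIC}^{(m)}_r(S)$ has curvature zero and $\theta$ is an $\cO_{X'}$-linear action of ${\rm Sym}\,\cT_{X'}$ on $M_0$ by horizontal endomorphisms. We call these pairs parabolic Higgs bundles.
\end{defi}

\begin{rem}
The name is explained by Cartier descent. If the log structure is trivial, then $M_0=F^*M_0^\nabla$, and we obtain the usual Higgs bundles on $X'$.

Suppose that the log structure comes from a simple normal crossing divisor. Then $F$ factors through the $q$-th root stack of $X'$ along its components. Locally $X$ is a $\mu_q^n$-torsor over this stack, and a $\cD^{(m)}$-action of curvature zero is a descent datum for the torsor. So we obtain log Higgs bundles on $X'$ with a $\theta$-stable parabolic structure with weights in $q^{-1}\mathbb Z$. The underlying bundle is $M_0^\nabla$.

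In general, the log Cartier descent theorem \cite[\S4.3]{Oh} describes these pairs by indexed $\mathcal B^{(m+1)}$-modules with a Higgs field.
\end{rem}

The \emph{Hitchin base} is the affine space $\bA_r=\bigoplus_{i=1}^rH^0(X',{\rm Sym}^i\Omega^1_{X'})$. The curvature of an object of ${\rm MIC}^{(m)}_r$ is horizontal, and so is the field $\theta$ of an object of ${\rm HIG}^{(m)}_r$. By (C2), their characteristic polynomials descend to $X'$. They define the Hitchin morphisms
\[
{\rm MIC}^{(m)}_r\longrightarrow\bA_r\longleftarrow{\rm HIG}^{(m)}_r .
\]

Let $\tau$ be the tautological section of ${\rm Sym}\,\cT_{X'}\otimes\Omega^1_{X'}$ and let $(a_i)$ be the universal point of $\bA_r$. Following \cite{CN}, we define $B_r$ as the quotient of ${\rm Sym}\,\cT_{X'}\otimes\cO_{\bA_r}$ by the coefficients of
\[
\tau^r+a_1\tau^{r-1}+\dots+a_r\ \in\ {\rm Sym}\,\cT_{X'}\otimes\cO_{\bA_r}\otimes{\rm Sym}^r\Omega^1_{X'} .
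\]
Each coefficient $\tau_a$ satisfies a monic equation, so $B_r$ is coherent. By the Cayley--Hamilton theorem, the action of ${\rm Sym}\,\cT_{X'}$ on an $S$-point of either stack factors through $B_{r,S}$.

\subsection{Main theorem}

\begin{theo}\label{main}
Let $\cX$ be a log variety over a finitely generated ring $R$, and let $r\geq1$. There is an integer $p_0$ with the following property. Let $X$ be a geometric fiber of $\cX$ of characteristic $p>p_0$, and let $m\geq0$. Then there are an \'etale surjection $T\to\bA_r$ and an isomorphism of stacks over $T$
\[
C^{-1}:\ {\rm HIG}^{(m)}_r\times_{\bA_r}T\ \xrightarrow{\ \cong\ }\ {\rm MIC}^{(m)}_r\times_{\bA_r}T .
\]
At a geometric point, the $\theta$-stable coherent $\cD^{(m)}$-submodules of $M_0$ correspond bijectively to the coherent $\cD^{(m)}$-submodules of $C^{-1}(M_0,\theta)$. Corresponding submodules have the same Hilbert polynomial for any polarization of $X$. In particular $C^{-1}$ preserves stability and semistability.
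\end{theo}

\begin{proof}
By noetherian induction we may assume that $R$ is a domain of characteristic zero, and we may shrink it. We may then assume that the formation of $H^0({\rm Sym}^i\Omega^1)$ commutes with base change for $i\leq r$, and that these modules are free. So $\bA_r$ and $(B_r,\tau)$ are defined over $R$.

The twist $X'$ is a geometric fiber of $\cX$ over the same point of $\Spec R$ as $X$. We apply Corollary \ref{large} to $X^{(m)}\to X'$ and then use (C3). This gives $T$ and a splitting module $\cL$ of level $m$ over $B_{r,T}$. We put
\[
C^{-1}(M_0,\theta)=\cL\otimes_{F^*B_{r,T}}M_0,
\]
where $B_{r,T}$ acts on $M_0$ through $\theta$.

The algebra $F^*B_{r,T}$ is finite over $X\times T$, so $\cL$ is free locally on $X\times T$. Tensoring with $\cL$ or $\cL^{-1}$ therefore preserves local freeness of rank $r$ over $\cO_{X\times S}$. It also preserves the characteristic polynomial of the action of $\tau$. By Proposition \ref{morita}, $C^{-1}$ is an isomorphism of stacks over $T$.

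A $\cD^{(m)}$-submodule is stable under the curvature, so Proposition \ref{morita} also gives the bijection on submodules. Hilbert polynomials are unchanged because $\cL$ is numerically trivial on the fibers \cite[Th\'eor\`eme 4.6]{Kl}.
\end{proof}

\begin{cor}
For $p>p_0$ the two Hitchin morphisms have the same image. In particular, the set of characteristic polynomials of $p^{m+1}$-curvatures in rank $r$ is stable under the scaling action of $k^\times$.
\end{cor}

\begin{rem}\label{N}
Fix $N\geq1$ and put $\fa=\fa(\tau)$. At the cost of enlarging $p_0$, we may add to the spectral system the relation given by the quotient map $B_r\to B_r/\fa^N$. Then
\begin{equation}\label{normal}
\cL/\fa^N\cL\cong\cK(\tau).
\end{equation}
Thus on objects killed by $\fa^N$, the functor $C^{-1}$ is the exponential twisting.
\end{rem}

\section{Compatibility}

In this section we show that $C^{-1}$ can be chosen to respect tensor products and cohomology. Each condition amounts to finitely many relations in a spectral system, so the two can be imposed at the same time.

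\subsection{Tensor products}

The characteristic polynomial of a tensor product is a universal polynomial in those of the factors. This defines a morphism $\bA_r\times\bA_{r'}\to\bA_{rr'}$.

\begin{theo}\label{tensor}
Fix $\cX$, $r$ and $r'$. For every geometric fiber $X$ of large characteristic and every $m$, there is an \'etale surjection $T\to\bA_r\times\bA_{r'}$ with the following property. Over $T$ there are isomorphisms $C^{-1}$ as in Theorem \ref{main} in ranks $r$, $r'$ and $rr'$, and a functorial isomorphism
\[
C^{-1}(M_0\otimes M_0')\cong C^{-1}(M_0)\otimes C^{-1}(M_0') .
\]
\end{theo}

\begin{proof}
Over $\bA_r\times\bA_{r'}$, put $B=B_r\times B_{r'}\times B_{rr'}$ and $C=B_r\otimes B_{r'}$. Let $f_1,f_2:B\to C$ be the obvious maps through the first two factors. Let $f_3$ be the map through the third factor which sends $\tau$ to $\tau\otimes1+1\otimes\tau$. It is well defined by the Cayley--Hamilton theorem.

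With $(\epsilon_1,\epsilon_2,\epsilon_3)=(1,1,-1)$ this is a relation with $\sigma=0$. Corollary \ref{large} gives splitting modules $\cL_1,\cL_2,\cL_3$ on the three factors with $f_1^*\cL_1\otimes f_2^*\cL_2\cong f_3^*\cL_3$. We tensor this isomorphism over $F^*C_T$ with $M_0\otimes M_0'$.
\end{proof}

\subsection{Cohomology}

We take $m=0$ and denote by ${\rm DR}(M)$ the log de Rham complex of $M$.

\begin{theo}\label{coh}
In Theorem \ref{main} one can choose $p_0$ and $C^{-1}$ so that the following holds. For every $T$-scheme $S$ of finite type and every $S$-point $(M_0,\theta)$ of ${\rm HIG}^{(0)}_r\times_{\bA_r}T$, there is a functorial isomorphism
\[
F_*{\rm DR}\bigl(C^{-1}(M_0,\theta)\bigr)\cong\bigl(M_0^\nabla\otimes\Omega^\bullet_{X'},\ \theta\bigr)
\]
in the derived category of $X'\times S$. In particular $C^{-1}$ identifies the cohomology jump loci of the two stacks.
\end{theo}

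\begin{rem}
For nilpotent objects, a truncated form of this comparison is due to Ogus--Vologodsky \cite{OV} and Schepler \cite{S}. Lemma \ref{nil} below is an explicit version of their result.
\end{rem}

We write $B=B_{r,T}$, $\fa=\fa(\tau)$, and
\[
P=F_*{\rm DR}(\cL),\qquad G=(B\otimes\Omega^\bullet_{X'},\,-\tau\wedge).
\]
These are complexes of $B$-modules, and the terms of $G$ are locally free. Changing the sign of $\tau$ does not change the isomorphism class of $G$. We need four lemmas.

\begin{lemm}\label{local}
Let $M$ be a $B$-linear connection.

{\rm(1)} The coefficients of the curvature act on ${\rm DR}(M)$ by maps which are locally $B$-linearly homotopic to zero.

{\rm(2)} Suppose that the curvature is zero. Then locally $F_*{\rm DR}(M)$ is the direct sum of a contractible complex and of $M^\nabla\otimes\Omega^\bullet_{X'}$ with zero differential. The map $\bigwedge^\bullet\zeta_i:M^\nabla\otimes\Omega^\bullet_{X'}\to F_*{\rm DR}(M)$ is a quasi-isomorphism. The functor $M\mapsto M^\nabla$ is exact on such modules, and $(\fa^jM)^\nabla=\fa^jM^\nabla$.
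\end{lemm}

\begin{proof}
In log coordinates, ${\rm DR}(M)$ is the Koszul complex of commuting $B$-linear operators $\nabla_1,\dots,\nabla_n$. The coefficients of the curvature are $\nabla_a^p-\nabla_a$. This gives (1).

If these coefficients vanish, then $M$ is the direct sum of the joint eigenspaces $M_\lambda$ for $\lambda\in\mathbb F_p^n$. The summands of the Koszul complex with $\lambda\neq0$ are contractible. Since $\zeta_i(\dlog y)-\dlog y$ is exact, all the assertions of (2) follow.
\end{proof}

\begin{lemm}\label{perfect}
Assume \eqref{normal} for some $N\geq1$. Then $J\otimes_B^{\mathbf L}P\to J\otimes_BP$ is a quasi-isomorphism for every $B$-module $J$.
\end{lemm}

\begin{proof}
We work over a strict local ring of $\Spec B$. If $\fa$ is the unit ideal there, then $P$ is contractible by Lemma \ref{local} (1).

Otherwise choose a generator of $\cL$ which is horizontal modulo $\fa$. Then $P$ has the same terms as $F_*\Omega_X^\bullet\otimes B$, and the same differential modulo $\fa$. By Lemma \ref{local} (2), $F_*\Omega_X^\bullet$ is the sum of $\Omega^\bullet_{X'}$ and of complexes of the form $[L\xrightarrow{\rm id}L]$. The corresponding components of the differential of $P$ are isomorphisms, by Nakayama's lemma. Eliminating them shows that $P$ is homotopy equivalent to a complex with the free terms $B\otimes\Omega^j_{X'}$.
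\end{proof}

\begin{lemm}\label{nil}
Assume \eqref{normal} and $p\geq N+n$. Then there is a morphism $\gamma:G\to P/\fa^NP$ in the derived category of $B$-modules whose restriction to $U_i$ is $e_i\otimes\bigwedge^\bullet\zeta_i$.
\end{lemm}

\begin{proof}
We work modulo $\fa^N$. Let $\Delta^j$ be the algebraic simplex with barycentric coordinates $s_0,\dots,s_j$. On $U_{i_0\dots i_j}\times\Delta^j$ put
\[
h=\sum_as_ah_{i_0i_a},\qquad\zeta=\zeta_{i_0}+dh,\qquad e=\exp(-h(\tau))\,e_{i_0},
\]
where $d$ is the total differential. Neither $\zeta$ nor $e$ changes if $i_0$ is replaced by another vertex as base point. So they are compatible with restriction to faces.

The values of $\zeta$ are closed and $\nabla e=-\zeta(\tau)e$. Hence
\[
b\,\omega_1\wedge\dots\wedge\omega_l\longmapsto b\,e\otimes\zeta(\omega_1)\wedge\dots\wedge\zeta(\omega_l)
\]
is a $B$-linear chain map from $G$ to the de Rham complex of $\cK(\tau)$ on $U_{i_0\dots i_j}\times\Delta^j$.

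Its values have total degree at most $N-1+n<p$ in the $s_a$ and $ds_a$. In this range the integrals
\[
\int_{\Delta^j}s_1^{a_1}\cdots s_j^{a_j}\,ds_1\cdots ds_j=\frac{a_1!\cdots a_j!}{(a_1+\dots+a_j+j)!}
\]
make sense in $k$, and Stokes' formula holds. Integration over the simplices thus gives a chain map from $G$ to the \v Cech resolution of $P/\fa^NP$. Its component in \v Cech degree zero is $e_i\otimes\bigwedge^\bullet\zeta_i$.
\end{proof}

\begin{lemm}\label{AR}
Let $R$ be as in the proof of Theorem \ref{main}. After shrinking $R$, there is an $N$, independent of the fiber $X$ and of $T$, such that $\fa^N\otimes G^\vee\to\fa\otimes G^\vee$ is zero in the derived category of $B$-modules.
\end{lemm}

\begin{proof}
The algebra $B_r$, the ideal $\fa$ and the complex $G$ are defined over $R$, and we first work there. Let $Z$ be the sheaf of cycles of $G^\vee$. Since $G^\vee$ is a Koszul complex, $\fa Z\subset dG^\vee$. By the Artin--Rees lemma there is a $c$ such that, for all $j$,
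\[
Z\cap\fa^{j+c+1}G^\vee\subset\fa^{j+1}Z\subset d(\fa^jG^\vee).
\]
So $\fa^{j+c+1}G^\vee\to\fa^jG^\vee$ is zero on cohomology sheaves. These complexes lie in $n+1$ consecutive degrees, so a composite of $n+1$ such maps is zero in the derived category. We take $N=1+(n+1)(c+1)$.

Now shrink $R$ so that $B_r$, $B_r/\fa$ and $B_r/\fa^N$ are flat over $R$. The vanishing is then preserved by base change to $k$, and by the flat base change to $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{coh}]
In each step of the noetherian induction, take $N$ as in Lemma \ref{AR}. We impose \eqref{normal} and require $p\geq N+n$.

By Lemma \ref{perfect} there are distinguished triangles
\[
\fa^j\otimes^{\mathbf L}P\longrightarrow P\longrightarrow P/\fa^jP .
\]
The obstruction to lifting $\gamma$ to $P$ lies in $H^1(G^\vee\otimes\fa^N\otimes^{\mathbf L}P)$. Its image in $H^1(G^\vee\otimes\fa\otimes^{\mathbf L}P)$ is zero by Lemma \ref{AR}. Hence there is a morphism $\mu:G\to P$ which agrees with $\gamma$ modulo $\fa$.

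Let $(M_0,\theta)$ be an $S$-point and put $M=C^{-1}(M_0,\theta)$. Consider the composite
\begin{equation}\label{comp}
G\otimes_BM_0^\nabla\xrightarrow{\ \mu\ }P\otimes_BM_0^\nabla\longrightarrow F_*{\rm DR}(M).
\end{equation}
Its source is the Higgs complex. That it is a quasi-isomorphism is a local assertion. So we may assume that $\mu$ is a chain map whose reduction modulo $\fa$ is homotopic to $\bigwedge^\bullet\zeta_i$.

Filter both ends of \eqref{comp} by the powers of $\fa$. On the $j$-th graded piece we obtain, up to homotopy, the map of Lemma \ref{local} (2) for $\fa^jM_0/\fa^{j+1}M_0$. That map is a quasi-isomorphism. Thus the cone of \eqref{comp} is a bounded complex of coherent $B_S$-modules which is acyclic modulo every power of $\fa$. Its $\fa$-adic completion is therefore acyclic.

On the other hand, $\fa$ kills the cohomology of both ends of \eqref{comp}. For the source this holds because it is a Koszul complex, and for the target it is Lemma \ref{local} (1). So the cohomology of the cone is killed by $\fa^2$ and equals its own completion. Hence it is zero.
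\end{proof}

\end{document}
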